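\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{No rate of decay of a negative curvature ensures\\
an isometric immersion in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}
{\bf Abstract.} {\small For any positive continuous function $\eps$, we
construct a smooth complete metric on the plane which has no $C^3$ isometric
immersion in $\R^3$, although its curvature satisfies $-\eps(r)\le K<0$ and is
monotone along the rays from the origin. Hence a rate of decay of the
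curvature, the criterion suggested by Yau, is never sufficient, and neither is
finite total curvature. The proof regards the Gauss--Codazzi equations as a
linearly degenerate hyperbolic system and follows an arbitrary solution to
infinity in Lagrangian coordinates.}
\end{minipage}
\end{center}

\section{Introduction}

Every compact part of a smooth, complete, simply connected surface of negative
curvature can be isometrically immersed in $\R^3$ (see \cite{Po73,HH06}). For
the whole surface this may fail. Hilbert \cite{Hi01} proved that it fails for
the hyperbolic plane. Efimov \cite{Ef64,Ef68} excluded $C^2$ immersions when
the curvature $K$ is bounded above by a negative constant, and also when
$|K|^{-1/2}$ has bounded gradient. In all these cases the total curvature is
infinite. Yau \cite{Ya82} asked for a sufficient condition under which a
complete negatively curved surface is realized in $\R^3$, and suggested that a
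rate of decay of the curvature might be one. We refer to \cite{HH06,HL23} for
surveys.

The main positive answer is due to Hong \cite{Ho93}. A smooth, complete, simply
connected surface with $K<0$ has a smooth isometric immersion in $\R^3$ if, in
geodesic polar coordinates $(r,\theta)$,
\begin{itemize}
\item[(H1)] for some $\sigma>0$, $r^{2+\sigma}|K|$ is decreasing in $r$ outside
a compact set;
\item[(H2)] $\pa_\theta\log|K|$, $\pa_\theta^2\log|K|$ and
$r\pa_r\pa_\theta\log|K|$ are bounded.
\end{itemize}
Cao, Huang and Wang \cite{CHW16} allowed a slower decay. Cao, Han, Huang and
Wang \cite{CHHW23} reached finite total curvature, again with restrictions on
the oscillation of $K$. Weak solutions are constructed in
\cite{CSW10,CS15,Li26}, and $C^{1,1}$ surfaces with branch points in
\cite{SV21}. None of these works decides whether decay alone is enough. To our
knowledge, no smooth complete plane with $K<0$ and finite total curvature was
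known to be non-immersible.

There are also local obstructions, such as the $C^{2,1}$ metric of Pogorelov
\cite{Pg71} and the recent smooth metric of \cite{OA26}. They require the
curvature to vanish somewhere, since a smooth metric is locally immersible
where $K\ne0$. In our setting the obstruction has to come from infinity, and
the difficulty is that nothing is known about the growth of the immersion.

Our tool comes from linearly degenerate hyperbolic systems. For such systems of
rich type, Peng and Yang \cite{PY12}, following \cite{LPR09}, use a Lagrangian
coordinate $dY_i=N_i(dx-\lambda_i\,dt)$ for each family of characteristics.
They follow the solution for all time in these coordinates and obtain the
limiting position and speed of each wave. We apply this idea to the asymptotic
curves of an unknown immersion, with $r$ as time. The Lagrangian mass of these
curves is almost conserved at large distance, and a definite part of it must
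escape to infinity. Deep inside the escaping bundle, the waves coming from the
sides no longer arrive.

In this way we prove that, for a class of metrics with rapidly decaying
curvature, every immersion contains an unbounded region determined by its data
on a compact arc (Theorem \ref{T3}). We then choose the metric so that no such
region can exist. The result is Theorem \ref{T4}: {\em however fast the
prescribed decay, there is a smooth complete metric on $\R^2$ with $K<0$ which
has this decay, satisfies {\rm(H1)}, and has no $C^3$ isometric immersion in
$\R^3$.} We first recall the equations.

Let $g$ be a smooth metric on $\R^2$ with $K=-k^2$, $k>0$. We put
$Q=\frac12\log k$ and denote by $J$ the rotation by $\pi/2$. Let $F$ be a $C^3$
isometric immersion, and let $N$ be the unit normal with
$N\times dF=dF\circ J$. Write $dN=dF\circ S$. The Gauss--Codazzi equations are
\[
 \det S=-k^2,\qquad (\nabla_XS)Y=(\nabla_YS)X .
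\]
Thus $JS$ has the eigenvalues $k$ and $-k$, with unit eigenvector fields
$e_1,e_2$ of class $C^1$. These are the asymptotic directions. We choose their
signs so that the angle $\omega$ from $e_1$ to $e_2$ lies in $(0,\pi)$. An
integral curve of $e_i$ is called an {\em $i$-curve}, and {\em forward} means
in the direction of $e_i$. By the Poincar\'e--Bendixson theorem, each half of
an $i$-curve tends to infinity, and an $i$-curve meets a transversal arc at
most once.

Let $A_1$ be $k$ times the projection on $e_1$ along $e_2$, and
$A_2=kI-A_1$. These are the tensors $\frac12(kI\pm JS)$, so that
\begin{equation}\label{cod}
 (\nabla_XA_i)Y-(\nabla_YA_i)X=\tfrac12\big((Xk)Y-(Yk)X\big).
\end{equation}
Consider the 2-curves $x(\xi,s)$ issued from a transversal arc, where $\xi$ is
a parameter on the arc and $s$ is the arclength. We define their {\em mass
density} $m_1>0$ by $A_1\pa_\xi x=\pm m_1e_1$. Then
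\begin{equation}\label{mass}
 k\,dA=m_1\sin\omega\,d\xi\,ds,\qquad
 k\,d\ell=m_1|d\xi|\quad\text{on a 1-curve},
\end{equation}
where $dA$ is the area and $d\ell$ the length. The density $m_2$ of a family of
1-curves is defined in the same way with $A_2$.

\begin{prop}\label{P1}
Along forward 2-curves and forward 1-curves, respectively,
\begin{equation}\label{lag}
 \nabla_s(m_1e_1)=-m_1\sin\omega\,J\nabla Q,\qquad
 \nabla_s(m_2e_2)=m_2\sin\omega\,J\nabla Q .
\end{equation}
In particular, $|\pa_s\log m_i|\le\sin\omega\,|\nabla Q|$ and
\begin{equation}\label{rot}
 \langle\nabla_{e_2}e_1,Je_1\rangle=-\sin\omega\;e_1Q,\qquad
 \langle\nabla_{e_1}e_2,Je_2\rangle=\sin\omega\;e_2Q .
\end{equation}
\end{prop}

\begin{proof}
Let $X=\pa_\xi x$. We have $\nabla_sX=\nabla_Xe_2$ and $A_1e_2=0$. By
(\ref{cod}),
\[
 \nabla_s(A_1X)=(\nabla_{e_2}A_1)X-(\nabla_XA_1)e_2
 =\tfrac12\big((e_2k)X-(Xk)e_2\big).
\]
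Only the component $\pm(m_1/k)e_1$ of $X$ contributes on the right, and
$(e_2k)e_1-(e_1k)e_2=-\sin\omega\,J\nabla k$. This gives the first equation.
The second one is symmetric.
\end{proof}

\begin{remark}
Proposition \ref{P1} is a form of the classical equations of the asymptotic net
(see \cite{Ro62,HH06}). The slopes $\lambda_i=d\theta/dr$ of the $i$-curves
solve
\[
 \pa_r\lambda_1+\lambda_2\pa_\theta\lambda_1=f_1,\qquad
 \pa_r\lambda_2+\lambda_1\pa_\theta\lambda_2=f_2,
\]
where $f_1,f_2$ contain no derivative of the unknowns. The left side is the
reduced Born--Infeld system of \cite[Section 5]{PY12}. The form $m_1\,d\xi$ is
closed when $k$ is constant, and it plays the role of $dY_i$.
\end{remark}

Section 2 introduces the metrics and studies their geodesics. Section 3
describes the asymptotic curves at infinity. The non-existence theorem is
proved in Section 4, and Section 5 compares it with the existence results.

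\section{Explicit metrics and their geodesics}

Given a continuous function $\eps:[0,\infty)\to(0,\infty)$, let
\[
 \bar k(r)=\min\Big\{\min_{[0,r]}\sqrt\eps,\ 10^{-2}(1+r)^{-5}\Big\},
 \qquad R_n=100^n\quad(n\ge1).
\]
Our metrics depend on parameters $c_0>c_1>\cdots>0$ and
$\delta_1,\delta_2,\ldots$ such that
\begin{equation}\label{par}
 c_{n-1}\le\bar k(R_n+1),\qquad 1/\delta_n\in\{4,5,6,\ldots\}.
\end{equation}
Fix a smooth nondecreasing function $\zeta$, equal to $0$ on $(-\infty,0]$ and
to $1$ on $[1,\infty)$. We set
$\varrho_n(\theta)=R_n+\delta_n\big(2+\cos(\theta/\delta_n)\big)$ and
\begin{equation}\label{k}
 k=\frac{\hat k}{1+r^2},\qquad
 \hat k=c_0-\sum_{n\ge1}(c_{n-1}-c_n)\,
 \zeta\Big(\frac{r-\varrho_n(\theta)}{\delta_n^2}\Big).
\end{equation}
Thus $\hat k$ drops from $c_{n-1}$ to $c_n$ across the thin corrugated
{\em layer} $\varrho_n\le r\le\varrho_n+\delta_n^2$, which lies in
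$R_n<r<R_n+1$. It is constant between two layers. Finally, let
\begin{equation}\label{g}
 g=dr^2+B^2d\theta^2,\qquad B_{rr}=k^2B,\quad B|_{r=0}=0,\quad B_r|_{r=0}=1 .
\end{equation}
Near the origin, $k$ is a smooth function of $r^2$. Hence $g$ is a smooth
complete metric on $\R^2$ with curvature $-k^2$, and $r$ is the distance to the
origin. The reflection $\theta\mapsto-\theta$ is an isometry.

For a unit vector $e$, we denote by $a(e)$ the angle from $\pa_r$ to $e$. The
next two lemmas hold for every choice of the parameters.

\begin{lemma}\label{L21}
We have $0<k\le\bar k$, $r\le B\le rB_r$ and $1\le B_r\le1.001$. The number
$\kappa=\int k^2dA$ lies in $(0,1)$, and
\[
 {\cal E}(R)=\int_{r>R}\big(k+r|\nabla k|\big)\,dA\longrightarrow0
 \quad\text{as } R\to\infty .
\]
Outside the layers, $r|\nabla Q|\le1$. At every point other than the origin,
\begin{equation}\label{cone}
 |\nabla Q|\le-3\,eQ\qquad\text{if } |a(e)|\le1 .
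\end{equation}
\end{lemma}

\begin{proof}
The bound on $k$ follows from (\ref{par}). Since $B$ is convex in $r$, we have
$r\le B\le rB_r$, and so $(\log B_r)_r\le r\bar k^2$. This bounds $B_r$ and
$\kappa=\int(B_r|_{r=\infty}-1)\,d\theta$. From $|\varrho_n'|\le1$ we get
$|k_\theta|\le-k_r$, and $k_\theta=0$ for $r\le100$. Hence
$|k_\theta|/B\le-k_r/100$, which gives (\ref{cone}). An integration by parts in
$r$ then shows that ${\cal E}(R)\to0$. Outside the layers,
$|\nabla Q|=r/(1+r^2)$.
\end{proof}

Let $\gamma_e$ be the complete oriented geodesic tangent to $e$. We denote by
$D(e)$ its signed distance to the origin, counted positively when the origin is
on its left, that is, when $0<a(e)<\pi$. If $|a(e)|\le1$, we denote by
$\Theta(e)$ the limit of the polar angle along $\gamma_e$ in the forward
direction. For a $C^1$ path of unit vectors $e(s)$ based at $x(s)$, we put
\[
 y_0=\langle x',Je\rangle,\qquad y_1=\langle\nabla_se,Je\rangle .
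\]

\begin{lemma}\label{L22}
{\rm(i)} We have $r|\sin a|\le|D|\le r$ and $|D'|\le2(|y_0|+r|y_1|)$.
Moreover, $D'\le0$ if $y_0\ge r|y_1|$.

{\rm(ii)} If $|a|\le1$, then $|\Theta-\theta-a|\le10^{-3}|a|$. Along a path on
which $|a|\le1$, the increment $\Delta\Theta$ satisfies
\[
 |\Delta\Theta|\le2\int(|y_0|+|y_1|)\,ds,\qquad
 \Delta\Theta\ge\frac12\int y_1\,ds\quad\text{if } y_0,y_1\ge0 .
\]
If $y_0,y_1\ge0$ and $r$ increases to infinity along the path, then
$\liminf\theta\ge\Theta(e(0))$. The symmetric statements hold if
$y_0,y_1\le0$.
\end{lemma}

\begin{proof}
A geodesic with arclength $t$ satisfies
\[
 \dot r=\cos a,\qquad \dot\theta=\frac{\sin a}{B},\qquad \dot a=-B_r\dot\theta .
\]
Let $t_0$ be the time at which it is closest to the origin. Since
$(r\sin a)^{\displaystyle\cdot}=\sin a\cos a\,(1-rB_r/B)$, the function
$r|\sin a|$ is largest at $t_0$. This proves the first bounds in (i), and shows
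that $a\to0$ as $t\to\infty$. Then $\Theta-\theta=-\int\dot a/B_r\,dt$ gives the
first bound in (ii).

Let $t=0$ correspond to $x(s)$. The normal component of the variation of the
geodesics $\gamma_{e(s)}$ is $Y=y_0Y_0+y_1Y_1$, where $\ddot Y_j=k^2Y_j$ and
$(Y_0,\dot Y_0)=(1,0)$, $(Y_1,\dot Y_1)=(0,1)$ at $t=0$. We have $Y_0\ge1$ and
$Y_1=Y_0\int_0^tY_0^{-2}$, so that $|Y_1|\le|t|Y_0$. As $K<0$, the distance to
the origin at time $t$ is at least $|t-t_0|$. Therefore $|t_0|\le r$ and
\[
 Y_0(t_0)\le1+Y_0(t_0)\int_0^\infty t\,\bar k(t)^2dt,
\]
whence $Y_0(t_0)\le2$. The rest of (i) follows from $D'=-Y(t_0)$.

Suppose that $|a|\le1$. For $\rho>r$, let $\Theta^\rho$ be the polar angle at
which the forward geodesic meets the circle of radius $\rho$, at time $t_\rho$.
Then
\[
 (\Theta^\rho)'=\frac{Y}{B\cos a}\Big|_{t=t_\rho}.
\]
On the forward geodesic $\dot r\ge1/2$, so $\int_0^\infty(1+t)k^2dt\le10^{-4}$.
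It follows that $t\le Y_1\le1.01\,t$ and $1\le Y_0\le1+t/100$. As
$\rho\to\infty$, we have $t_\rho/\rho\to1$ and $a(t_\rho)\to0$, uniformly on
compact paths. For large $\rho$ we thus get $(\Theta^\rho)'=b_0y_0+b_1y_1$ with
$0\le b_0\le1$ and $1/2\le b_1\le2$. We integrate and let $\rho\to\infty$ to
obtain the bounds on $\Delta\Theta$.

Finally, if $y_0,y_1\ge0$, then $\Theta^\rho$ is nondecreasing until the path
reaches $r=\rho$, where $\Theta^\rho=\theta$. This gives the last assertion.
\end{proof}

Now let $F$ be a $C^3$ isometric immersion of $g$, and put $a_1=a(e_1)$,
$a_2=a_1+\omega$. The following lemma provides monotone substitutes for the
Riemann invariants.

\begin{lemma}\label{L23}
{\rm(i)} Along a forward 2-arc on which $|a_1|\le1$, the function $\Theta(e_1)$
is nondecreasing, and $|\Delta\log m_1|\le6\,\Delta\Theta(e_1)$.

{\rm(ii)} Along a forward 2-arc on which $|a_1-\pi|\le1$, the function
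$\Theta(-e_1)$ is nonincreasing.

{\rm(iii)} Along a forward 1-arc on which $|a_2|\le1$, the function
$\Theta(e_2)$ is nonincreasing, and $|\Delta\log m_2|\le6\,|\Delta\Theta(e_2)|$.
\end{lemma}

\begin{proof}
In case (i), (\ref{rot}) and (\ref{cone}) give $y_0=\sin\omega>0$ and
\[
 y_1=-\sin\omega\;e_1Q\ge\tfrac13\sin\omega\,|\nabla Q|
 \ge\tfrac13|\pa_s\log m_1| .
\]
We conclude by Lemma \ref{L22}. In cases (ii) and (iii), the same computation
gives $y_0=-\sin\omega$ and $y_1\le-\frac13\sin\omega\,|\nabla Q|$.
\end{proof}

\section{Long-time behaviors of asymptotic curves}

In this section $g$ is any metric (\ref{g}) and $F$ is any $C^3$ isometric
immersion of $g$. No bound on the second fundamental form is assumed. We begin
by showing that some mass escapes to infinity.

\begin{lemma}\label{L31}
Uncountably many 2-curves have a half along which
\begin{equation}\label{good}
 \int\sin\omega\,\big(1+r|\nabla Q|\big)\,ds<\infty .
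\end{equation}
\end{lemma}

\begin{proof}
On the trivial bundle $\R^2\times\R^3$, consider the two metric connections
\[
 \nabla^0Z=dZ-(N\times dN)\times Z,\qquad \nabla^1Z=dZ+k\,dF\times Z .
\]
The first one makes $N$ parallel and is the Levi-Civita connection on tangent
vectors, so its curvature has norm $k^2$. The curvature of the second one has
norm at most $|\nabla k|+k^2$. Since $N\times dN=dF\circ(A_1-A_2)$, their
difference is the vector product with $2\,dF\circ A_1$. {\em In particular,
they coincide along 2-curves.} We use the standard estimate that the holonomy
of a metric connection around a piecewise $C^1$ Jordan curve differs from the
identity, in operator norm, by at most the integral of the norm of the
curvature over the enclosed disc.

Let $C$ be the circle $r=R$, with unit tangent $\tau$ and measure
$d\mu=|A_1\tau|\,d\ell$. This measure has no atoms, and it is carried by the
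open set $C^*$ where $e_2$ is transversal to $C$. Let ${\cal T}\subset C^*$ be
the set of points whose outward half 2-curve never returns to $C$.

For $p\in C^*\setminus{\cal T}$, follow the outward half-curve until its first
return. Together with an open arc $C_p$ of $C$, it bounds a disc $\Omega_p$
lying outside $C$. By the holonomy estimate, the parallel transports of
$\nabla^0$ and $\nabla^1$ along $C_p$ differ by at most
$\int_{\Omega_p}(|\nabla k|+2k^2)\,dA$. Since 2-curves do not cross, two such
discs are nested or have disjoint interiors.

Let $U=\bigcup_pC_p$. A point of $C^*\setminus({\cal T}\cup U)$ is an endpoint
of a component of $U$, so these points form a countable set. Finitely many arcs
$C_p$ cover $U$ up to an arbitrarily small $\mu$-measure. We keep those with
maximal $\Omega_p$, which are disjoint. On the remaining part of $C$, the two
transports differ by at most twice its $\mu$-measure. All the transports are
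orthogonal maps, so these errors add up.

The holonomy of $\nabla^0$ around $C$ is a rotation of angle
$\kappa_R=\int_{r<R}k^2dA$. That of $\nabla^1$ is within $\int_Ck\,d\ell$ of the
identity. Hence
\[
 2\sin\frac{\kappa_R}2\le\int_Ck\,d\ell
 +\int_{r>R}\big(|\nabla k|+2k^2\big)\,dA+2\mu({\cal T}).
\]
By Lemma \ref{L21}, we can fix $R\ge1$ so large that
$\mu({\cal T})\ge\kappa/4$ and ${\cal E}(R)<\kappa/8$.

Label the outward half-curves from ${\cal T}$ by the arclength $\xi$ on $C$, so
that $d\mu=m_1(\xi,0)\,d\xi$. They are pairwise disjoint, and (\ref{mass})
gives
\[
 \int_{\cal T}d\xi\int_0^\infty m_1\sin\omega\,\big(1+r|\nabla Q|\big)\,ds
 \le{\cal E}(R)<\frac12\int_{\cal T}m_1(\xi,0)\,d\xi .
\]
For $\xi$ in a set of positive measure, the inner integral is therefore less
than $m_1(\xi,0)/2$. By Proposition \ref{P1}, this integral bounds the
variation of $m_1(\xi,\cdot)$. Thus $m_1\ge m_1(\xi,0)/2$ along these curves,
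and (\ref{good}) follows.
\end{proof}

From now on we only use Proposition \ref{P1} and the results of Section 2.
They remain true if we change the signs of $e_1,e_2$ and compose $F$ with the
reflection $\theta\mapsto-\theta$, provided that $(e_1,e_2)$ is positively
oriented at the end.

\begin{lemma}\label{L32}
After such changes, there are a sector
$V=\{r>1,\ |\theta-\theta_0|<0.01\}$ and a compact 1-arc $I$ with the following
properties. Let $\gamma$ and $\gamma'$ be the forward 2-curves from the initial
and final points of $I$, and let $\cal S$ be the closed strip bounded by
$\gamma$, $I$, $\gamma'$ on the forward side of $I$. Then ${\cal S}\subset V$,
$|a_1|<0.1$ on $I$, and $\int_\gamma\sin\omega\,ds<\infty$.
\end{lemma}

\begin{proof}
Consider a half-curve satisfying (\ref{good}). By (\ref{rot}) and Lemma
\ref{L22}(i), $D(e_1)$ is bounded on it, so $\sin a_1\to0$. For one choice of
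sign, $a(\pm e_1)\to0$. By Lemma \ref{L22}(ii), $\Theta(\pm e_1)$ then
converges, and so does $\theta$.

Uncountably many of these half-curves share the same signs. After the changes
above, they are forward half-curves on which $a_1\to0$. For some $\theta_0$,
uncountably many of them end in the open set $V\cap\{|a_1|<0.1\}$. Cover this
set by countably many flow boxes of $e_2$ contained in it, each with a 1-arc as
cross-section. One of these 1-arcs is crossed by three of our curves which stay
in $V$ afterwards. The three forward half-curves bound two adjacent strips. The
complement of $V$ is connected and does not meet their boundaries, so it meets
at most one of the two strips. We take the other one.
\end{proof}

The behavior of the two boundary curves now extends to every point of the
strip.

\begin{lemma}\label{L33}
We have $|a_1|<0.2$ everywhere in $\cal S$.
\end{lemma}

\begin{proof}
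In $V$, Lemma \ref{L22}(ii) gives
\begin{equation}\label{near}
 |\Theta(e)-\theta_0-a(e)|\le0.011\qquad\text{if } |a(e)|\le1 .
\end{equation}
Suppose that $a_1\in[0.2,\pi-0.2]$ at a point of $\cal S$. The forward 2-curve
from this point stays in $\cal S$, because $e_2$ points into $\cal S$ along
$I$. By (\ref{near}) and Lemma \ref{L23}(i)--(ii), we have
$a_1\in[0.17,\pi-0.17]$ all along it. Lemma \ref{L22}(i) then gives
$D(e_1)\ge r/6$.

The curve tends to infinity. For large $n$, it contains an arc which crosses
the annulus $R_n+1\le r\le R_{n+1}$ from the inner circle to the outer one.
There is no layer in this annulus, so on this arc
\[
 r|y_1|\le r|\nabla Q|\sin\omega\le\sin\omega=y_0 .
\]
Hence $D(e_1)$ is nonincreasing on the arc. We obtain $R_{n+1}/6\le R_n+1$,
which is false.

Suppose next that $a_1\in[-\pi+0.2,-0.2]$ at a point of $\cal S$. We apply the
same argument with $(e_2,\theta)$ replaced by $(-e_2,-\theta)$. As long as the
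backward 2-curve is in $\cal S$, it has $a_1\in[-\pi+0.17,-0.17]$, and it
cannot tend to infinity in $\cal S$. It must therefore reach $I$, where
$|a_1|<0.1$. This is again a contradiction.

Thus $a_1$ is everywhere at distance less than $0.2$ from $\pi\mathbb Z$. Since
$\cal S$ is connected and contains $I$, the lemma follows.
\end{proof}

\begin{defin}\label{D3}
A {\em channel} is a region
${\cal D}=\{r\ge T,\ \theta_-(r)\le\theta\le\theta_+(r)\}$ with $T\ge1$,
contained in a sector of aperture at most $1$, together with a point $O$ of its
initial arc ${\cal D}\cap\{r=T\}$, such that:
\begin{itemize}
\item[\rm(i)] $|a_1|\le1/2$ and $|a_2|\le1/2$ in $\cal D$;
\item[\rm(ii)] the graph of $\theta_-$ is a 2-curve and the graph of $\theta_+$
is a 1-curve;
\item[\rm(iii)] both forward asymptotic curves from $O$ stay in $\cal D$.
\end{itemize}
\end{defin}

We can now state the conclusion of this section.

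\begin{theorem}\label{T3}
Every $C^3$ isometric immersion of a metric {\rm(\ref{g})} has a channel,
possibly after composition with the reflection $\theta\mapsto-\theta$.
\end{theorem}

\begin{proof}
An asymptotic arc lying in $r\ge T$, whose tangent satisfies $|a|\le1/2$, has
\begin{equation}\label{tail}
 \int k\,d\ell\le2\int_T^\infty\bar k\,dr ,
\end{equation}
and the right side tends to $0$ as $T\to\infty$.

By Lemmas \ref{L33} and \ref{L23}(i) and by (\ref{near}), the density $m_1$ of
the forward 2-curves from $I$ has a positive lower bound. A forward 1-curve
starting on $\gamma$ enters $\cal S$ and can leave it only through $\gamma'$.
To do so it must cross all these 2-curves. By (\ref{mass}) and (\ref{tail}),
this is impossible if it starts far enough.

There are arbitrarily distant points of $\gamma$ where $\omega<0.1$. Otherwise
we would eventually have
\[
 \frac{dr}{ds}=\cos(a_1+\omega)\le11\sin\omega
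\]
on $\gamma$, and $r$ would be bounded. We can thus choose a compact arc
$I'\subset\gamma$ on which $\omega<0.1$ and whose forward 1-curves stay in
$\cal S$.

On $I'$ we have $-0.2<a_2<0.3$. Along these 1-curves, $a_2>a_1>-0.2$, and Lemma
\ref{L23}(iii) with (\ref{near}) gives $a_2<0.33$. The same lemma shows that
their density $m_2$ has a positive lower bound. Label them by $\eta\in[0,1]$,
increasing in the forward direction of $I'$. For large $r$ they are graphs over
$r$, ordered by $\eta$, and they fill the region between the two extreme ones.

In this region, $\eta$ increases along forward 2-curves, with
$k\,d\ell=m_2\,d\eta$. By (\ref{tail}), if $T$ is large, the increase of $\eta$
along any 2-arc in $r\ge T$ is less than $1/2$. We take for $\theta_-$ the
forward 2-curve from the point $(r,\eta)=(T,0)$, for $\theta_+$ the 1-curve
$\eta=1$, and for $O$ the point $(r,\eta)=(T,1/2)$.
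\end{proof}

\section{Non-existence of isometric immersions}

Our main theorem reads as follows.

\begin{theorem}\label{T4}
For every continuous function $\eps:[0,\infty)\to(0,\infty)$, there is a
complete $C^\infty$ metric $g$ on $\R^2$, with geodesic polar coordinates
$(r,\theta)$, such that:
\begin{itemize}
\item[\rm(i)] $-\eps(r)\le K<0$, and $(1+r^2)^2|K|$ is nonincreasing in $r$;
\item[\rm(ii)] $g$ has no isometric immersion of class $C^3$ in $\R^3$.
\end{itemize}
\end{theorem}

We prepare the proof with three lemmas about channels. In a channel, both
families are graphs over $r$, and forward 2-curves cross 1-curves in the
direction of increasing $\theta$. It follows from Definition \ref{D3}(ii) that
the two backward curves from any point of $\cal D$ stay in $\cal D$ until they
reach the initial arc.

Let ${\cal Q}\subset{\cal D}$ be the closed region between the two forward
curves from $O$, and let $W(r)$ be its angular width. The forward curves from
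any point of $\cal Q$ stay in $\cal Q$. We say that the channel has {\em size
at most $n$} if
\[
 T+1\le n,\qquad W(T+1)\ge\frac1n,\qquad
 \frac1\omega+|\pa_\theta a_1|+|\pa_\theta a_2|\le n
 \quad\text{on the initial arc}.
\]
Since $F$ is $C^3$, every channel has size at most $n$ for some $n$.

The first lemma is a one-sided condition imposed by the future of the solution.

\begin{lemma}\label{L41}
Let $\varrho$ be a constant or one of the functions $\varrho_n+\delta_n^2$. Let
$\Gamma\subset{\cal Q}$ be an arc of the curve $r=\varrho(\theta)$, of length
$L$, with endpoints $p,q$ such that $\theta(p)<\theta(q)$. Then
\[
 a_1(p)-a_2(q)\le10\,L .
\]
\end{lemma}

\begin{proof}
We claim that $\Theta(e_1(p))\le\Theta(e_2(q))$. Follow the forward 2-curve
from $p$ and the forward 1-curve from $q$. If they meet at a point $z$, Lemmas
\ref{L22} and \ref{L23} give
\[
 \Theta(e_1(p))\le\Theta(e_1(z))\le\Theta(e_2(z))\le\Theta(e_2(q)).
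\]
Suppose that they do not meet. Both are graphs over $r-\varrho(\theta)\ge0$, so
the first one always has the smaller polar angle. By Lemma \ref{L22}(ii), the
lower limit of $\theta$ on the first one is at least $\Theta(e_1(p))$, and the
upper limit of $\theta$ on the second one is at most $\Theta(e_2(q))$. The
claim follows.

Move $e_1(p)$ along $\Gamma$ to $q$, keeping the angle $a$ constant. Since
$|y_1|=B_r|\theta'|\le1.001\,|x'|$, this changes $\Theta$ by at most $5L$. At
the fixed point $q$, the function $\Theta-a/2$ is nondecreasing in $a$. This
proves the lemma.
\end{proof}

The second lemma gives the regularity inherited from the past. The bound
(\ref{grad}) is the usual consequence of linear degeneracy (compare
\cite{Ro62,Ho93}).

\begin{lemma}\label{L42}
Fix $n\ge1$ and the parameters $c_0,\ldots,c_{n-1}$,
$\delta_1,\ldots,\delta_{n-1}$. There is a constant $C_n$, independent of the
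other parameters and of the immersion, such that every channel of size at most
$n$ satisfies
\begin{equation}\label{grad}
 |\nabla a_1|+|\nabla a_2|\le\frac{C_n}\omega
 \qquad\text{in }{\cal D}_n={\cal D}\cap\{r\le\varrho_n(\theta)\}.
\end{equation}
Moreover, there is a point $x_0$ with $r(x_0)=R_n$ such that
\begin{equation}\label{x0}
 \omega(x_0)\ge\frac1{C_n},\qquad
 \Big\{0\le r-R_n\le\frac1{C_n},\ |\theta-\theta(x_0)|\le\frac1{C_n}\Big\}
 \subset{\cal Q}.
\end{equation}
\end{lemma}

\begin{proof}
In $\{r\le\varrho_n(\theta)\}$, the metric is the one obtained by omitting from
(\ref{k}) all the terms of index at least $n$. Below, $C$ depends only on $n$
and on this fixed smooth metric in $1\le r\le R_n+1$. The backward curves from
a point of ${\cal D}_n$ stay in ${\cal D}_n$, because $r-\varrho_n(\theta)$
increases along forward curves.

For $x\in{\cal D}_n$, let $\xi\le\eta$ be the polar angles at which its 2-curve
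and its 1-curve meet the initial arc. These are $C^1$ Lagrangian coordinates.
With a point $(\xi,\eta)$, the set ${\cal D}_n$ contains the characteristic
triangle $\xi\le\xi'\le\eta'\le\eta$. We have
\[
 \pa_\xi x=-h_1e_1,\qquad \pa_\eta x=h_2e_2,\qquad h_i=m_i/k .
\]
At every point,
\begin{equation}\label{dth}
 \pa_\theta=\frac B{\sin\omega}\big(-\cos a_2\;e_1+\cos a_1\;e_2\big).
\end{equation}
On the initial arc $\pa_\theta=\pa_\xi+\pa_\eta$, so $1/C\le h_i\le C$ there.
The curves in ${\cal D}_n$ have length at most $2(R_n+1)$. By Proposition
\ref{P1}, the bounds $1/C\le h_i\le C$ hold in all of ${\cal D}_n$. The same
proposition gives
\[
 \pa_\eta a_1=h_2\Phi_1,\quad \pa_\eta\log h_1=h_2\Psi_1,\qquad
 \pa_\xi a_2=h_1\Phi_2,\quad \pa_\xi\log h_2=h_1\Psi_2,
\]
where $\Phi_i,\Psi_i$ are smooth functions of $(x,a_1,a_2)$ determined by the
fixed metric.

In particular, $x$, $a_2$ and $h_2$ are $C$-Lipschitz in $\xi$. For $\xi<\xi'$,
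the difference $d(\eta)=a_1(\xi,\eta)-a_1(\xi',\eta)$ therefore satisfies
\[
 |d(\xi')|\le C(\xi'-\xi),\qquad |d'(\eta)|\le C|d(\eta)|+C(\xi'-\xi).
\]
Gronwall's lemma yields $|\pa_\xi a_1|\le C$, and in the same way
$|\pa_\eta a_2|\le C$. Thus the derivatives of $a_1,a_2$ in the directions
$e_1,e_2$ are bounded. Since these directions make the angle $\omega\le1$, we
obtain (\ref{grad}).

Now let $p$ and $q$ be the points at radius $r$ on the 1-curve and on the
2-curve from $O$. Lemma \ref{L41} gives
\[
 W'(r)=\frac{\tan a_2(q)}{B(q)}-\frac{\tan a_1(p)}{B(p)}\ge-CW(r),
 \qquad T+1\le r\le R_n .
\]
Hence $W(R_n)\ge1/C$. By (\ref{dth}), $\pa_\theta\xi\ge1/(C\omega)$ on the
circle $r=R_n$, whereas $\xi$ varies by at most $1$. The middle third of the
arc ${\cal Q}\cap\{r=R_n\}$ thus contains a point $x_0$ with
$\omega(x_0)\ge1/C$. The two sides of $\cal Q$ satisfy $|d\theta/dr|\le1$, and
(\ref{x0}) follows.
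\end{proof}

The last lemma shows that a corrugated layer makes the two previous ones
incompatible. On crossing the layer, both asymptotic directions turn, on
average, to the direction conjugate to the layer, and this direction oscillates
with the corrugation.

\begin{lemma}\label{L43}
Fix $n$ and the parameters as in Lemma \ref{L42}. If $c_n$ is small enough, and
if $\delta_n$ is then small enough, no $C^3$ isometric immersion has a channel
of size at most $n$, whatever the later parameters are.
\end{lemma}

\begin{proof}
Suppose that there is such a channel, and let $x_0$ be given by Lemma
\ref{L42}. We identify tangent vectors with their components in the frame
$(\pa_r,B^{-1}\pa_\theta)$. Put $\alpha_i=a_i(x_0)$ and
$E_i=(\cos\alpha_i,\sin\alpha_i)$.

\smallskip
{\em Step 1. The choice of $c_n$.} For $|\nu|\le1/100$, let
$\tau(\nu)=(-\sin\nu,\cos\nu)$. Then $\tau=-X_1E_1+X_2E_2$, where
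\[
 X_1=\frac{\cos(\alpha_2-\nu)}{\sin(\alpha_2-\alpha_1)}>0,\qquad
 X_2=\frac{\cos(\alpha_1-\nu)}{\sin(\alpha_2-\alpha_1)}>0 .
\]
Let $Z(\nu)=X_1E_1+X_2E_2$, and let $\phi(\nu)\in(\alpha_1,\alpha_2)$ be its
angle. Since $E_1\cdot E_2>0$, we have $|Z|\ge|\tau|=1$. Moreover,
\[
 \frac d{d\nu}\log\frac{X_2}{X_1}=\tan(\alpha_1-\nu)-\tan(\alpha_2-\nu)<0,
\]
so $\phi$ is strictly decreasing. Put $\nu_0=\arctan(1/B(x_0))$. The triple
$(\alpha_1,\alpha_2,\nu_0)$ lies in the compact set
\[
 |\alpha_i|\le\frac12,\qquad \alpha_2-\alpha_1\ge\frac1{C_n},\qquad
 \frac1{2R_n}\le\nu_0\le\frac1{R_n}.
\]
Hence there is $\beta\in(0,1)$, depending only on $n$ and $C_n$, such that
\begin{equation}\label{gap}
 \phi(-\nu_0)-\phi(\nu_0)\ge\beta .
\end{equation}
We fix $c_n\le\beta c_{n-1}/10$ and write
\[
 k^-=\frac{c_{n-1}}{1+R_n^2},\qquad k^+=\frac{c_n}{1+R_n^2},\qquad
 \delta=\delta_n .
\]
The symbols $O(\cdot)$ and $o(\cdot)$ below refer to $\delta\to0$. They are
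uniform with respect to the immersion, the channel and the later parameters.

\smallskip
{\em Step 2. Crossing the layer.} Choose angles $\theta^-$ and
$\theta^+=\theta^-+\pi\delta$ within $O(\delta)$ of $\theta(x_0)$, with
$\theta^\pm/\delta\equiv\pm\pi/2\pmod{2\pi}$. Let $\sigma^\pm$ be the arc of
the curve $r=\varrho_n(\theta)$ on which $|\theta-\theta^\pm|\le\delta^{3/2}$.
Its unit tangent is $\tau(\pm\nu_0)+o(1)$. By (\ref{x0}), everything below
takes place in $\cal Q$. By (\ref{grad}) we have
$|\nabla(\omega^2)|\le2C_n$ in ${\cal D}_n$. So $\omega\ge1/(2C_n)$ near $x_0$
in ${\cal D}_n$, and $e_i=E_i+O(\delta)$ on $\sigma^\pm$.

Let $\ell$ be the length of $\sigma^-$. Consider the forward 2-curves from
$\sigma^-$, labelled by the arclength $\xi$. On $\sigma^-$ we have
$m_1=k^-X_1(-\nu_0)+o(1)$. These curves cross the layer within a length
$O(\delta^2)$ and sweep out a region $\Omega$. By (\ref{cone}), the integral of
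$|\nabla Q|$ along each of them is $O(1)$, so $m_1=O(1)$ in $\Omega$. Our frame
rotates by $O(\delta^2)$ along each of them. Integrating (\ref{lag}) and using
(\ref{mass}), we find
\begin{equation}\label{flux}
 \int m_1e_1\,d\xi\,\Big|_{\rm out}
 =\int m_1e_1\,d\xi\,\Big|_{\rm in}
 -\frac12\int_\Omega J\nabla k\,dA+O(\delta^2\ell),
\end{equation}
where ``in'' and ``out'' denote the two edges of the layer.

In $\Omega$, formula (\ref{k}) gives
\[
 -J\nabla k=\frac{|\nabla\hat k|}{1+R_n^2}\,\big(\tau(-\nu_0)+o(1)\big)+O(1).
\]
Since $\delta^2=o(\delta^{3/2})$, each curve $r-\varrho_n(\theta)=$ const of
the layer meets $\Omega$ in an arc of length $\ell(1+o(1))$. By the coarea
formula,
\[
 -\int_\Omega J\nabla k\,dA=\ell\,\big((k^--k^+)\,\tau(-\nu_0)+o(1)\big).
\]
As $2X_1E_1+\tau=Z$, equation (\ref{flux}) becomes
\begin{equation}\label{out1}
 \int m_1e_1\,d\xi\,\Big|_{\rm out}
 =\frac\ell2\,\big(k^-Z(-\nu_0)-k^+\tau(-\nu_0)+o(1)\big).
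\end{equation}
We repeat the computation for the forward 1-curves from $\sigma^+$, with the
second equation of (\ref{lag}). If $\ell'$ is the length of $\sigma^+$, the
identity $2X_2E_2-\tau=Z$ gives
\begin{equation}\label{out2}
 \int m_2e_2\,d\eta\,\Big|_{\rm out}
 =\frac{\ell'}2\,\big(k^-Z(\nu_0)+k^+\tau(\nu_0)+o(1)\big).
\end{equation}

\smallskip
{\em Step 3. The contradiction.} Recall that $|Z|\ge1$ and
$k^+\le\beta k^-/10$. The angle of the vector (\ref{out1}) is therefore at
least $\phi(-\nu_0)-\beta/5-o(1)$. This vector is a positive combination of
vectors $e_1$ with $|a_1|\le1/2$. Hence there is a point $p$ on the outer edge
of the layer such that
\[
 a_1(p)\ge\phi(-\nu_0)-\beta/5-o(1),\qquad \theta(p)=\theta^-+o(\delta).
\]
In the same way, (\ref{out2}) provides a point $q$ on the outer edge such that
\[
 a_2(q)\le\phi(\nu_0)+\beta/5+o(1),\qquad \theta(q)=\theta^++o(\delta).
\]
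For small $\delta$, we have $\theta(p)<\theta(q)$, and (\ref{gap}) gives
$a_1(p)-a_2(q)\ge\beta/2$. On the other hand, Lemma \ref{L41} gives
$a_1(p)-a_2(q)\le O(\delta)$. This is impossible if $\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Take $c_0=\bar k(R_1+1)$. For $n=1,2,\ldots$, choose $c_n$ and then $\delta_n$
so small that (\ref{par}) and the conclusion of Lemma \ref{L43} hold. Let $g$
be the metric (\ref{g}). Property (i) follows from (\ref{k}) and
$k^2\le\bar k^2\le\eps$.

If $g$ had a $C^3$ isometric immersion, Theorem \ref{T3} would provide one with
a channel. This channel would have size at most $n$ for some $n$, contrary to
Lemma \ref{L43}.
\end{proof}

\begin{remark}
The theorem does not cover immersions which are only $C^2$ or $C^{1,1}$. Our
proof needs the Lipschitz bound on the initial arc, and we do not know whether
these metrics have immersions of such lower regularity. Also, the theorem
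controls $K$ but not its derivatives, which are large in the layers.
\end{remark}

\section{Examples}

We apply Theorem \ref{T4} to the two kinds of sufficient conditions recalled in
the introduction.

\subsection{Metrics satisfying Hong's decay condition}

For the metric $g$ of Theorem \ref{T4}, the function
$r^3|K|=r^3(1+r^2)^{-2}\,\hat k^2$ is strictly decreasing in $r$ for $r\ge2$.
Thus (H1) holds with $\sigma=1$.

\begin{corol}
Hong's theorem is false without the hypothesis {\rm(H2)}, even if {\rm(H1)} is
supplemented by any prescribed rate of decay of $|K|$.
\end{corol}

The corrugation of the layers is the only cause of the failure. Fix $j\ge0$ and
replace $\varrho_n$ in (\ref{k}) by the constant $R_n+2\delta_n$ for all $n>j$.
The resulting metric $g_j$ satisfies (H1) and (H2), because its curvature is
independent of $\theta$ outside a compact set. By Hong's theorem, $g_j$ has a
smooth isometric immersion. It coincides with $g$ for $r\le R_{j+1}$, so every
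compact part of $(\R^2,g)$ is smoothly immersible. The curvatures of $g$ and of
the rotationally symmetric metric $g_0$ differ only in annuli of widths at most
$3\delta_n$, whose total area can be made as small as we wish.

\subsection{Almost Euclidean metrics of finite total curvature}

Take $\eps(r)=\eps_0\exp(-e^r)$ with $\eps_0>0$ small. The proof of Lemma
\ref{L21} gives $1\le B/r\le B_r\le1+O(\eps_0)$ and
$\int|K|\,dA=O(\eps_0)$. This yields the following statement.

\begin{corol}
For every $\lambda>0$, there is a smooth complete metric $g$ on $\R^2$ with
$K<0$ and
\[
 \int|K|\,dA<\lambda,\qquad
 dx^2+dy^2\le g\le(1+\lambda)(dx^2+dy^2),
\]
which has no $C^3$ isometric immersion in $\R^3$.
\end{corol}

In particular, the existence theorem of \cite{CHHW23} does not extend to all
complete, simply connected, negatively curved surfaces of finite total
curvature.

\end{document}
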